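\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cS{{\mathcal S}}
\def\cM{{\mathcal M}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cZ{{\mathcal Z}}
\def\n#1{{\left\|{#1}\right\|}}
\def\supp{\operatorname{supp}}
\def\Div{\operatorname{div}}

\title[Wave equations with coefficients below $C^{1,1}$]
{Sharp fixed-time $L^p$ estimates for wave equations with coefficients below $C^{1,1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the loss of derivatives in the fixed-time $L^p(\R^n)$ estimate for wave equations whose coefficients are less regular than $C^{1,1}$. If the second differences of the coefficients are $o(|h|^2\log^2|h|)$, then any loss greater than the Euclidean one, $(n-1)|1/p-1/2|$, suffices. For every other modulus, and in particular for every H\"older class $C^s$ with $s<2$, the sharp loss is $n|1/p-1/2|$. The upper bounds come from a multiscale form of the local-to-global argument of Ruzhansky and Sugimoto.
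\end{abstract}

\maketitle

\section{Introduction}\label{S1}

Consider an elliptic operator
\[
L=-\Div(A(x)\nabla)\quad(x\in\R^n,\ n\geq2),
\]
where $A(x)$ is a real symmetric matrix with $\Lambda^{-1}I\leq A(x)\leq\Lambda I$ for some $\Lambda\geq1$. We ask for which $\alpha\geq0$ the operator
\[
W_\alpha(t)=(1+L)^{-\alpha/2}e^{-it\sqrt L}
\]
is bounded on $L^p(\R^n)$. Such an $\alpha$ bounds the number of derivatives that solutions of $\partial_t^2u+Lu=0$ lose in $L^p$ at the time $t$. For $1<p<\infty$ the following is known:
\begin{itemize}
\item if $A=I$, the loss is exactly $(n-1)|1/p-1/2|$ (Miyachi \cite{Mi}, Peral \cite{Pe});
\item if $A$ is smooth, the same loss suffices locally (Seeger, Sogge and Stein \cite{SSS});
\item if $A\in C^{1,1}$, it suffices for a range of $p$, which is the full range when $n=2,3$ (Hassell and Rozendaal \cite{HR}, building on Smith \cite{Sm});
\item it suffices for certain diagonal operators with Lipschitz coefficients, each of which depends on a single variable (Frey and Portal \cite{FP});
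\item for arbitrary $A$, any loss greater than $n|1/p-1/2|$ suffices, by general multiplier theorems (see Duong, Ouhabaz and Sikora \cite{DOS}).
\end{itemize}
For general coefficients below $C^{1,1}$, for instance Lipschitz ones, this leaves a gap between $n-1$ and $n$. The corresponding question for Strichartz estimates has been answered. There, $C^s$ coefficients cause an additional loss proportional to $(2-s)/(2+s)$ (Tataru \cite{Ta}, Smith and Tataru \cite{ST}), which disappears as $s\to2$. We close the gap for fixed-time estimates, and find that the loss jumps.

Let $K:(0,1]\to[1,\infty)$ be non-increasing. We write $A\in\cZ_K$ if $A$ is a continuous matrix as above and, for some $C$,
\begin{equation}\label{class}
|A(x+h)+A(x-h)-2A(x)|\leq C|h|^2K(|h|)\quad(x\in\R^n,\ 0<|h|\leq1).
\end{equation}
A bounded $K$ gives $C^{1,1}$, and $K(\delta)=\delta^{s-2}$ gives the H\"older--Zygmund class of order $s\in(0,2)$. Our main result covers every unbounded $K$.

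\begin{thm}\label{main}
Let $K$ be unbounded, and let $1<p<\infty$, $p\neq2$.
\begin{itemize}
\item[(i)] Suppose that
\begin{equation}\label{small}
K(\delta)=o(\log^2\delta)\quad(\delta\to0).
\end{equation}
Then $W_\alpha(t)$ is $L^p(\R^n)$-bounded for all $A\in\cZ_K$ and $t\in\R$ if and only if $\alpha>(n-1)|1/p-1/2|$.
\item[(ii)] Suppose that \eqref{small} fails. Then $W_\alpha(t)$ is $L^p(\R^n)$-bounded for all $A\in\cZ_K$ and $t\in\R$ if and only if $\alpha\geq n|1/p-1/2|$.
\end{itemize}
\end{thm}

The sufficiency in (i) also holds for $p=1,\infty$ and for bounded $K$. It applies to the Zygmund class $C^2_*$, which satisfies \eqref{class} with $K(\delta)=\log(e/\delta)$. The necessity in (i) shows that the endpoint estimate of \cite{HR} extends to no class $\cZ_K$ with $K$ unbounded. We do not discuss the endpoint for bounded $K$. In (ii) the sufficiency is elementary, and the point is the necessity. A single coefficient serves for all H\"older classes:

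\begin{thm}\label{single}
There is a function $c:\R^n\to[1/2,2]$, equal to $1$ outside a compact set and of class $C^{1,\beta}$ for every $\beta<1$, with the following property. For $A=cI$, the operator $W_\alpha(1)$ is unbounded on $L^p(\R^n)$ whenever $1<p<\infty$ and $0\leq\alpha<n|1/p-1/2|$.
\end{thm}

Our upper bounds rest on the local-to-global argument of Ruzhansky and Sugimoto \cite{RS}. They divide space according to the size of a function $H$ which vanishes on the singular support of the kernel. Where $H$ is large the kernel is small, and on a sublevel set of $H$ they use only the $L^2$ bound and the Cauchy--Schwarz inequality. For rough $A$ no single $H$ is at hand, since even the rays need not be unique. We therefore attach a function $H_\delta$ to each regularisation $A_\delta$ of $A$. As $\delta$ decreases the relevant sublevel sets grow, but the $L^2$ error of the regularisation decreases fast enough to pay for them. The criterion is given in Section \ref{S2} and verified in Section \ref{S3}. Truncation of the coefficients is taken from \cite{Sm}, and the decomposition into sectors from \cite{SSS}. Moment bounds for wave packets, with exponential growth in time, are familiar in semiclassical analysis \cite{CR}.

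The examples are in Section \ref{S4}. A chain of thin lenses repeatedly stretches a wave front by a factor $M$, cuts it into pieces, and stacks the pieces with different delays. This requires second derivatives of size only $\log^2M$. After many steps a pulse of thickness $1/\lambda$ has become almost $\lambda$ pulses, and these fill a set of almost unit volume, up to small powers of $\lambda$. The model is the baker's map (see \cite{BV}). The idea of following Lagrangian pieces along an expanding direction, far beyond the range of wave packets, is that of Anantharaman and Nonnenmacher \cite{AN}.

Among related results, a logarithmic threshold for $L^2$ estimates with coefficients depending on time goes back to Colombini, De Giorgi and Spagnolo \cite{CDS}. Counterexamples to Strichartz estimates below $C^{1,1}$ were first given by Smith and Sogge \cite{SS}. See also \cite{CaR} for a weak type version of \cite{RS}, and \cite{DS} for Fourier integral operators with rough phases and amplitudes.

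\section{A multiscale local-to-global argument}\label{S2}

In this section $A$ is only measurable. We use the following standard facts; see \cite{Ou,DOS,Si}. The semigroup $e^{-sL}$ is contractive on every $L^p$, and its kernel is real, symmetric, continuous, and has Gaussian upper bounds. Consequently
\begin{equation}\label{kernel}
|\chi(\sqrt L/\lambda)(x,y)|\leq C_N\lambda^n(1+\lambda|x-y|)^{-N}
\end{equation}
for every $N$, uniformly for even $\chi$ in a bounded subset of $C_c^\infty(\R)$. Also $(1+L)^{-\alpha/2}$ maps $L^p$ to $L^2$ if $1<p\leq2$ and $\alpha\geq n(1/p-1/2)$. Waves propagate with speed at most $\Lambda^{1/2}$. Finally, the binomial series shows that
\begin{equation}\label{binom}
(1-z(1+L)^{-1})^{\beta}\quad(0\leq z\leq1,\ \beta\geq0)
\end{equation}
is bounded on every $L^p$, uniformly in $z$ and $A$. This includes $\sqrt L(1+L)^{-1/2}$.

Fix $t$. For $\chi\in C_c^\infty$ supported in $[1/2,2]$ and $\lambda\geq1$, let $k_\lambda(x,y)$ be the kernel of $e^{-it\sqrt L}\chi(\sqrt L/\lambda)$. It is symmetric, and \eqref{kernel} gives
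\begin{equation}\label{L2}
\n{k_\lambda(\cdot,y)}_2\lesssim\lambda^{n/2}.
\end{equation}

\begin{defn}\label{conc}
We call $e^{-it\sqrt L}$ \emph{uniformly concentrated} if for each such $\chi$ and each $\varepsilon>0$ there is a constant $C$ with the following property. For all $y\in\R^n$, $\lambda\geq1$ and $r\in[\lambda^{-1},1]$ there is a set $E\subset\R^n$ such that
\begin{itemize}
\item[(A1)] $|E|\leq C\lambda^\varepsilon r$;
\item[(A2)] $\n{k_\lambda(\cdot,y)}_{L^2(\R^n\setminus E)}\leq C\lambda^{(n-1)/2+\varepsilon}r^{-1/2}$.
\end{itemize}
\end{defn}

\begin{thm}\label{crit}
The operator $W_\alpha(t)$ is $L^p(\R^n)$-bounded if $1<p<\infty$ and $\alpha\geq n|1/p-1/2|$. If $e^{-it\sqrt L}$ is uniformly concentrated, then it is also bounded if $1\leq p\leq\infty$ and $\alpha>(n-1)|1/p-1/2|$.
\end{thm}

We first dispose of the kernel far from the diagonal. Put $R=2\Lambda^{1/2}|t|+2$.

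\begin{lem}\label{far}
We have $\int_{|x-y|\geq R}|k_\lambda(x,y)|\,dx\lesssim\lambda^{-1}$, uniformly in $y$ and for $\chi$ in a bounded set.
\end{lem}

\begin{proof}
The function $k_\lambda(\cdot,y)$ is the value at time $t$ of the wave with data $\chi(\sqrt L/\lambda)\delta_y$ and $-i\sqrt L\chi(\sqrt L/\lambda)\delta_y$. For $\rho\geq R$, its restriction to $\rho\leq|x-y|\leq2\rho$ depends only on the data in $|x-y|\geq\rho/2$. By \eqref{kernel} it has $L^2$ norm $O((\lambda\rho)^{-N})$ for every $N$. Apply the Cauchy--Schwarz inequality and sum over $\rho=2^jR$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
A dyadic partition of unity gives $W_\alpha(t)=T_0+T_1$, where $T_0$ has bounded spectral support and
\[
T_1=\sum_{\lambda=2^j\geq1}\lambda^{-\alpha}m_\lambda(\sqrt L/\lambda)\,e^{-it\sqrt L}\chi(\sqrt L/\lambda)
\]
with $m_\lambda$ bounded in $C_c^\infty(0,\infty)$. Splitting $e^{-its}$ into its even and odd parts, we see from \eqref{kernel} and \eqref{binom} that $T_0$ is bounded on every $L^p$. By duality we may assume $p\leq2$.

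For the first assertion, write $f=\sum f_Q$ along a grid of unit cubes, and let $Q^*$ be the $R$-neighbourhood of $Q$. Lemma \ref{far} and Schur's test bound $\sum_Q1_{\R^n\setminus Q^*}T_1f_Q$ in $L^p$. The sets $Q^*$ have bounded overlap, so
\[
\Big\|\sum_Q1_{Q^*}T_1f_Q\Big\|_p^p\lesssim\sum_Q\n{T_1f_Q}_2^p\lesssim\sum_Q\n{f_Q}_p^p.
\]

For the second, let $\lambda=2^J$, and let $E_j$ be the set of Definition \ref{conc} for $r=2^j/\lambda$. The ball $B=B(y,R)$ is covered by $E_0$, the sets $E_{j+1}\setminus E_j$ with $0\leq j<J$, and $B\setminus E_J$. We use the Cauchy--Schwarz inequality on each of them. By \eqref{L2}, (A1) and (A2), each contributes $O(\lambda^{(n-1)/2+3\varepsilon/2})$ to $\n{k_\lambda(\cdot,y)}_1$. With Lemma \ref{far} we obtain
\[
\sup_y\n{k_\lambda(\cdot,y)}_1\lesssim\lambda^{(n-1)/2+2\varepsilon}.
\]
By interpolation with $L^2$, the terms of $T_1$ have $L^p$ operator norm $O(\lambda^{(n-1)(1/p-1/2)-\alpha+2\varepsilon})$. These are summable for small $\varepsilon$.
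\end{proof}

\section{Coefficients below the logarithmic threshold}\label{S3}

The sufficiency statements of Theorem \ref{main} follow from Theorem \ref{crit} and the next result.

\begin{thm}\label{pos}
If $A\in\cZ_K$ and \eqref{small} holds, then $e^{-it\sqrt L}$ is uniformly concentrated for every $t$.
\end{thm}

Throughout the proof $t$ stays in a bounded interval, $\lambda$ is large, and all estimates are uniform in $y$ and in
\begin{equation}\label{scales}
\lambda^{-3/4}\leq\delta\leq\lambda^{-1/2},\qquad\theta:=(\lambda\delta)^{-1}\in[\lambda^{-1/2},\lambda^{-1/4}].
\end{equation}
Let $\omega(\delta)$ be the supremum of the left side of \eqref{class} over $x$ and $|h|\leq\delta$. Put $\kappa^2=1+\sup\omega(\delta)/\delta^2$, the supremum being over the range \eqref{scales}. Then
\begin{equation}\label{kappa}
\kappa=o(\log\lambda).
\end{equation}

Take an even $\varphi^0\geq0$ in $C_c^\infty(|x|<1/2)$ with integral $1$. Let $\varphi=\varphi^0*\varphi^0$, $\varphi_\delta=\delta^{-n}\varphi(\cdot/\delta)$ and $A_\delta=A*\varphi_\delta$. Since $\varphi$ and the second derivatives of $\varphi^0$ are even, we have $|A-A_\delta|\leq\omega(\delta)$ and
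\begin{equation}\label{Adelta}
|\partial^\gamma A_\delta|\lesssim\kappa^2\delta^{2-|\gamma|}\quad(|\gamma|\geq2).
\end{equation}
The identity $A_\delta-A_{\delta/2}=(A-A_{\delta/2})*\varphi_\delta-(A-A_\delta)*\varphi_{\delta/2}$ gives $|\nabla(A_\delta-A_{\delta/2})|\lesssim\omega(\delta)/\delta$ at every scale. Summing, we find that $A$ is Lipschitz and
\begin{equation}\label{Aerr}
|A-A_\delta|+\delta|\nabla(A-A_\delta)|\lesssim\delta^2\log^2\lambda.
\end{equation}

We begin by freezing the coefficients in the initial data. Let $L_0=-\Div(A(y)\nabla)$.

\begin{lem}\label{frozen}
Let $\chi\in C_c^\infty(0,\infty)$ and $e=\chi(\sqrt L/\lambda)\delta_y-\chi(\sqrt{L_0}/\lambda)\delta_y$. Then $\lambda\n e_2+\n{\nabla e}_2\lesssim\lambda^{n/2}$.
\end{lem}

\begin{proof}
After a translation and a dilation, $y=0$, $|\nabla A|\lesssim\lambda^{-1}$ and $e=\chi(\sqrt L)\delta_0-\chi(\sqrt{L_0})\delta_0$. We must show that $\n e_2+\n{\nabla e}_2\lesssim\lambda^{-1}$. For smooth $f$,
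\begin{equation}\label{diff}
|(L-L_0)f|\lesssim\lambda^{-1}(|\nabla f|+|x||\nabla^2f|).
\end{equation}
With $h_s=e^{-sL_0}\delta_0$ we have
\[
h_1-e^{-L}\delta_0=\int_0^1e^{-(1-s)L}(L-L_0)h_s\,ds.
\]
For $s\leq1/2$ we use $\n{(L-L_0)h_s}_1\lesssim\lambda^{-1}s^{-1/2}$ and the $L^1\to L^2$ bound of the semigroup. For $s\geq1/2$ we use $\n{(L-L_0)h_s}_2\lesssim\lambda^{-1}$. Thus $\n{h_1-e^{-L}\delta_0}_2\lesssim\lambda^{-1}$. Duhamel's formula and \eqref{diff} also give
\[
\n{(e^{i\tau L}-e^{i\tau L_0})h_1}_2\lesssim\lambda^{-1}(1+|\tau|)^2.
\]
Writing $\chi(\sqrt s)=G(s)e^{-s}$ and applying Fourier inversion to $G$, we get $\n e_2\lesssim\lambda^{-1}$. The same bound for $s^2\chi(s)$, with \eqref{diff}, gives $\n{Le}_2\lesssim\lambda^{-1}$. Finally $\n{\nabla e}_2^2\lesssim\n{Le}_2\n e_2$.
\end{proof}

Let $\cS$ be the class of symbols satisfying $|\partial_x^\gamma\partial_\xi^{\gamma'}a|\leq C_{\gamma\gamma'}\delta^{-|\gamma|}\lambda^{-|\gamma'|}$ uniformly in all parameters, and let $a^w$ denote the Weyl quantisation. After a rescaling this is the usual semiclassical calculus with parameter $(\lambda\delta)^{-1}\leq1$; see \cite[Chapter 4]{Zw}. In particular, these operators are uniformly $L^2$-bounded and form an algebra. The symbol of $a^wb^w$ is
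\[
ab+\tfrac1{2i}\{a,b\},\qquad\{a,b\}=\partial_\xi a\cdot\partial_xb-\partial_xa\cdot\partial_\xi b,
\]
plus a remainder controlled by the symbol bounds of the pairs $(\partial_x^2a,\partial_\xi^2b)$, $(\partial_x\partial_\xi a,\partial_x\partial_\xi b)$ and $(\partial_\xi^2a,\partial_x^2b)$. The remainder vanishes if one factor is affine. Weights $(1+|\xi|/\lambda)^N$ are allowed.

Choose real $\beta,\rho\in C_c^\infty(0,\infty)$ with $\beta=1$ on $[1/4,4]$ and $\rho(s)=s$ near $\supp\beta$. Set
\[
P=(\xi\cdot A_\delta(x)\xi)^{1/2},\quad b=\beta(P/\lambda),\quad q=\lambda\rho(P/\lambda),\quad B=b^w,\quad Q=q^w.
\]
By \eqref{Adelta}, the symbols $a=b$ and $a=q/\lambda$ satisfy
\begin{equation}\label{symb}
a\in\cS,\qquad\partial_xa\in\cS,\qquad\partial_x^2a\in\kappa^2\cS.
\end{equation}
The operator $Q$ is bounded and self-adjoint, and $e^{-itQ}$ preserves the Schwartz space. Put $\chi_1(s)=\chi(s)/s$ and $g=\chi_1(\sqrt{L_0}/\lambda)\delta_y$.

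\begin{lem}\label{approx}
We have
\[
\n{k_\lambda(\cdot,y)-\lambda^{-1}BQe^{-itQ}g}_2\lesssim\lambda^{n/2}(\lambda\theta^2)^{-1}\log^2\lambda.
\]
\end{lem}

\begin{proof}
We compare $u=e^{-it\sqrt L}\chi_1(\sqrt L/\lambda)\delta_y$ with $v=Be^{-itQ}g$. The operator $L_\delta=-\Div(A_\delta\nabla)$ has Weyl symbol $P^2$ modulo $\kappa^2\cS$. Functions of $P$ have vanishing Poisson brackets, and $bq^2=bP^2$. Hence \eqref{symb} gives $\n{L_\delta B-BQ^2}_{2\to2}\lesssim\kappa^2$. Using also \eqref{Aerr} and $\n{\nabla^jB}_{2\to2}\lesssim\lambda^j$, we obtain
\[
\n{(\partial_t^2+L)v}_2\lesssim\lambda^{n/2}\lambda^2\delta^2\log^2\lambda.
\]

A symbol satisfying \eqref{symb} equals $a(y,\xi)+\sum(x_j-y_j)a_j$ with $a_j\in\cS$. Therefore $a^wf=a(y,D)f+O_{L^2}(\lambda^{n/2-1})$ when $f=\lambda^n\Psi(\lambda(\cdot-y))$ with $\Psi$ in a bounded set of Schwartz functions. It follows that
\[
\n{\nabla(Bg-g)}_2+\|BQg-\sqrt{L_0}\,g\|_2\lesssim\kappa^2\lambda^{n/2},
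\]
where we also used $|A_\delta(y)-A(y)|\leq\kappa^2/\lambda$. By Lemma \ref{frozen}, the initial energy norm of $u-v$ is $O(\kappa^2\lambda^{n/2})$. The energy inequality now gives
\[
\n{\partial_t(u-v)}_2\lesssim\lambda^{n/2}\lambda^2\delta^2\log^2\lambda.
\]
Since $\partial_tu=-i\lambda k_\lambda(\cdot,y)$ and $\lambda\delta^2=(\lambda\theta^2)^{-1}$, this is the claim.
\end{proof}

By a smooth homogeneous partition of unity in frequency, write $g=\sum_\nu g_\nu$ with $O(\theta^{1-n})$ terms, where $\widehat{g_\nu}$ is supported at angle $O(\theta)$ from a vector $\xi_\nu$ with $P(y,\xi_\nu)=1$. Then $e^{iy\cdot\xi}\widehat{g_\nu}$ is a bump function adapted to a box of length $\lambda$ along $\xi_\nu$ and of width $\lambda\theta$. Let $(x_\nu(t),\xi_\nu(t))$ be the Hamiltonian trajectory of $P$ starting at $(y,\xi_\nu)$. As $P$ is conserved, $|\xi_\nu(t)|\approx1$. Define
\[
X=\frac{\kappa(x-x_\nu(t))}\theta,\qquad\Phi=\frac{\xi_\nu(t)\cdot(x-x_\nu(t))}{\theta^2}.
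\]

\begin{lem}\label{packet}
For every $N$ and every $a\in\cS$,
\[
\n{(|X|^2+|\Phi|)^Na^we^{-itQ}g_\nu}_2\lesssim_N\lambda^{n/2+1}.
\]
\end{lem}

\begin{proof}
Let $\pi$ be the orthogonal projection onto $\R\xi_\nu(t)$, and define $s=s(t,\xi)$ by $\pi\xi=\lambda s\xi_\nu(t)$. For a constant $s_0\in[2/5,5/2]$ put
\[
\Xi=\frac{\xi-\lambda s_0\xi_\nu(t)}{\lambda\theta},\qquad Y=\frac{\xi-\pi\xi}{\lambda\theta}.
\]
We use two systems of affine symbols $Z$: the components of $(X,\Xi)$, and those of $(X,Y,\Phi)$. The symbol $\Phi$ has weight $2$ and all others have weight $1$. A \emph{word} is a product of operators $Z^w$ from one system, the empty product included. Let $\cM_N$ consist of the finite sums of operators $a^w\Pi$, with $a\in\cS$ and $\Pi$ a word of total weight at most $N$.

By \eqref{scales}, $\{Z,\cS\}\subset\cS$, and the brackets $\{Z,Z'\}$ within a system are constants of size $O(\kappa)$. Hence $\cM_N\cM_{N'}\subset\cM_{N+N'}$, and
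\begin{equation}\label{prod}
(aZ_1\cdots Z_j)^w\in\kappa^{\lfloor j/2\rfloor}\cM_N
\end{equation}
if $a\in\cS$ and the total weight is at most $N$. The derivation $\cD=\partial_t+i[Q,\cdot\,]$ sends $Z^w$ to the operator with symbol $\cD Z:=\partial_tZ+\{q,Z\}$. For $u=e^{-itQ}u_0$ we have
\begin{equation}\label{comm}
(\partial_t+iQ)\Pi u=(\cD\Pi)u.
\end{equation}

\emph{The first system.} The point $(x_\nu(t),\lambda s_0\xi_\nu(t))$ moves along the flow of $q$, so $\cD X$ and $\cD\Xi$ vanish there. Taylor's formula and \eqref{symb} give
\[
\cD X\in\cS X+\kappa\cS\,\Xi,\qquad\cD\Xi\in\kappa\cS X+\cS\,\Xi.
\]
Thus $\cD\Pi\in\kappa\cM_N$ for words of weight at most $N$. By \eqref{comm} and Gronwall's inequality, the maximum of $\n{\Pi u}_2$ over these words grows at most by the factor $e^{C_N\kappa|t|}$. By \eqref{kappa} this factor is $\lambda^{o(1)}$.

Cut $g_\nu$ into $O(\theta^{-1})$ pieces $g_{\nu,s_0}$ by a partition of unity at scale $\theta$ in $s(0,\xi)$. Their spatial scale is $(\lambda\theta)^{-1}\leq\theta$, so at $t=0$ we have $\n{\Pi g_{\nu,s_0}}_2\lesssim\kappa^N\lambda^{n/2}$. Therefore
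\begin{equation}\label{first}
\n{\Pi e^{-itQ}g_{\nu,s_0}}_2\lesssim_\Pi\lambda^{n/2+1}
\end{equation}
for every word of the first system.

\emph{The second system.} The segments
\[
\Gamma_t=\{(x_\nu(t),\lambda s\xi_\nu(t)):1/4\leq s\leq4\}
\]
move along the flow of $q$, and $q=P$ near them. So $\cD X$, $\cD Y$ and $\cD\Phi$ vanish on $\Gamma_t$. Moreover
\[
\theta^2\cD\Phi=\dot\xi_\nu\cdot(x-x_\nu)-\xi_\nu\cdot\dot x_\nu+\xi_\nu\cdot\partial_\xi q
\]
vanishes there to second order. Indeed, by Euler's identity its $x$-gradient on $\Gamma_t$ is $\dot\xi_\nu+\partial_xP(x_\nu,\xi_\nu)=0$, and its $\xi$-gradient is $(\partial_\xi^2P)\xi_\nu=0$.

Let $\psi=\psi(s)$ be a smooth cutoff supported in $(1/4,4)$ and equal to $1$ on $[1/3,3]$. Taylor's formula about $(x_\nu(t),\pi\xi)$ gives
\begin{gather*}
\psi\cD X\in\cS X+\kappa\cS Y,\qquad\psi\cD Y\in\kappa\cS X+\cS Y,\\
\psi\cD\Phi\in\cS XX+\cS XY+\cS YY.
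\end{gather*}
By \eqref{prod}, for a word of weight at most $N$, the operator $\cD\Pi$ is an element of $\kappa\cM_N$ plus terms $\Pi_1((1-\psi)\cD Z)^w\Pi_2$.

These last terms are negligible on $e^{-itQ}g_\nu$. To see this, fix $s_0$. Each symbol of the second system is a linear combination of $1,X,\Xi$ with coefficients $O(\lambda)$, and each $\cD Z$ is such a combination with coefficients in $\lambda\cS$. On $\supp(1-\psi)$ we have $|\theta\Xi|\gtrsim1$, so $1-\psi\in\theta^{2j}|\Xi|^{2j}\cS$ for every $j$. By \eqref{prod} and \eqref{first}, the terms in question send $e^{-itQ}g_{\nu,s_0}$ to functions of norm $O_j(\lambda^{C_N}(\kappa\theta)^{2j})$. Since $\theta\leq\lambda^{-1/4}$, the sum over $s_0$ is $O(1)$ for large $j$.

The shape of $\widehat{g_\nu}$ and the inequality $\lambda\theta^2\geq1$ give $\n{\Pi g_\nu}_2\lesssim\kappa^N\lambda^{n/2}$ at $t=0$. Gronwall's inequality now yields $\n{\Pi e^{-itQ}g_\nu}_2\lesssim_\Pi\lambda^{n/2+1}$ for all words of the second system. The lemma follows, because $\Pi a^w\in\cM_N$.
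\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}]
For bounded $\lambda$ take $E=\emptyset$. Otherwise, suppose first that $r\leq\lambda^{-1/2}$, and choose $\delta$ so that $\theta^2=r$. Define
\[
H_\delta(x)=\min_\nu\big(|x-x_\nu(t)|^2+|\xi_\nu(t)\cdot(x-x_\nu(t))|\big),\qquad E=\{H_\delta\leq\lambda^\varepsilon r\}.
\]
Then $|E|\lesssim\theta^{1-n}(\lambda^\varepsilon\theta^2)^{(n+1)/2}=\lambda^{(n+1)\varepsilon/2}r$. Outside $E$ we have $|X|^2+|\Phi|\geq\lambda^\varepsilon$ for every $\nu$. By Lemma \ref{packet} with large $N$, the function $\lambda^{-1}BQe^{-itQ}g$ has $L^2$ norm $O(1)$ there. Lemma \ref{approx} gives
\[
\n{k_\lambda(\cdot,y)}_{L^2(\R^n\setminus E)}\lesssim\lambda^{n/2}(\lambda r)^{-1}\log^2\lambda.
\]
Since $\lambda r\geq1$ and $\varepsilon$ is arbitrary, (A1) and (A2) follow. For $r=\lambda^{-1/2}$ the right side is $\lambda^{(n-1)/2}\log^2\lambda$, so the same set serves for all larger $r$.
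\end{proof}

\section{Counterexamples}\label{S4}

In this section $A=cI$ with $1/2\leq c\leq2$, $d=n-1$ and $0\leq\alpha\leq n$. By duality we may take $1<p<2$. We write $\Box=\partial_t^2+L$ and
\[
\cE(u,t)=\big(\n{\partial_tu(t)}_2^2+\|c^{1/2}\nabla u(t)\|_2^2\big)^{1/2},
\]
so that $|\cE(u,T)-\cE(u,1)|\leq\int_1^T\n{\Box u}_2\,dt$.

Fix $G\in C_c^\infty(1,2)$ such that $F(s)=\int e^{-isr}G(r)\,dr$ satisfies $2\int|F'|^2=1$. For $b\in C^\infty(S^{n-1})$, let $v_b$ be the spherical pulse
\[
\lambda^{-1/2}|x|^{-d/2}b(x/|x|)F(\lambda(t-|x|)),
\]
multiplied by a cutoff which is $0$ for $|x|\leq1/2$ and $1$ for $|x|\geq3/4$. Then $\cE(v_b,1)=\n b_2+O(\lambda^{-1/2}\n b_{C^1})$.

\begin{lem}\label{source}
There is $N=N(n)$ such that, if $c=1$ for $|x|<3$, then some solution of $\Box u=0$ satisfies
\begin{align*}
\cE(u-v_b,1)&\lesssim\lambda^{-1/2}\n b_{C^N},\\
\n{\partial_tu(t)}_p&\lesssim\n{W_\alpha(t)}_{p\to p}\,\lambda^{\alpha-n(1/p-1/2)}\n b_{C^N}\quad(t\in\R).
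\end{align*}
The constants depend only on $n$ and $\alpha$.
\end{lem}

\begin{proof}
Consider the free wave
\[
\tilde u=C_n\lambda^{-3/2}\int e^{i(x\cdot\xi-t|\xi|)}b(\xi/|\xi|)G(|\xi|/\lambda)|\xi|^{-d/2}\,d\xi.
\]
For a suitable $C_n$, stationary phase on the sphere gives $\nabla_{t,x}(\tilde u-v_b)=O(\lambda^{-1/2}\n b_{C^N})$ when $t=1$ and $1/2\leq|x|\leq2$. Outside this annulus both functions are negligible, by integration by parts.

The data of $\tilde u$ are $\lambda^{n/2-1}\Psi_0(\lambda x)$ and $\lambda^{n/2}\Psi_1(\lambda x)$, where the Schwartz seminorms of $\Psi_0,\Psi_1$ that we need are $O(\n b_{C^N})$. Cut them off smoothly to $|x|<1$, and let $u$ be the solution with the resulting data $u_0,u_1$. It is a free wave for $0\leq t\leq1$, which proves the first bound. Since $L=-\Delta$ near the data,
\[
\lambda\n{L^ju_0}_p+\n{L^ju_1}_p\lesssim\lambda^{2j-n(1/p-1/2)}\n b_{C^N}\quad(0\leq j\leq n).
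\]
Now $\partial_tu=\cos(t\sqrt L)u_1-\sqrt L\sin(t\sqrt L)u_0$, and $W_\alpha(-t)$ is the complex conjugate of $W_\alpha(t)$. The second bound follows from \eqref{binom} and the moment inequality for fractional powers of $1+L$.
\end{proof}

Lower bounds will come from the next lemma.

\begin{lem}\label{spread}
Let $f_i$ be finitely many functions in $L^2$ with $|f_i|\leq\mu$. Suppose that
\[
\Big\|\sum f_i\Big\|_2\geq\frac35,\qquad\Big\|f-\sum f_i\Big\|_2\leq\frac1{10},\qquad\sum_{i\neq j}\int|f_if_j|\leq\frac1{200}.
\]
Then $\n f_p\geq\mu^{1-2/p}/16$.
\end{lem}

\begin{proof}
Let $U=\sum|f_i|$. Where $U\geq2\mu$ we have $\sum|f_i|^2\leq U^2/2$, and hence $U^2\leq2\sum_{i\neq j}|f_if_j|$. So $\tilde f=1_{\{U<2\mu\}}\sum f_i$ satisfies $\|\tilde f\|_2\geq1/2$ and $\|f-\tilde f\|_2\leq1/5$. Therefore
\[
\tfrac12\|\tilde f\|_2^2\leq|\langle f,\tilde f\rangle|\leq\n f_p(2\mu)^{2/p-1}\|\tilde f\|_2^{2-2/p}.\qedhere
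\]
\end{proof}

Our approximate solutions are given by geometric optics. If $c|\nabla S|^2=1$, then
\begin{equation}\label{WKB}
\Box\big(gF(\lambda(t-S))\big)=\lambda\big(2c\nabla S\cdot\nabla g+g\Div(c\nabla S)\big)F'-\Div(c\nabla g)F.
\end{equation}
We use the variables
\begin{equation}\label{parax}
x=(x',x_n)=(\theta y,\tau),\quad c=(1+2\theta^2V(\tau,y))^{-1},\quad S=\tau+\theta^2s(\tau,y),
\end{equation}
with a new small parameter $\theta$. The eikonal equation becomes $\partial_\tau s+\mathcal H_\theta(\tau,y,\nabla_ys)=0$, where
\[
\mathcal H_\theta(\tau,y,\zeta)=\theta^{-2}\big(1-(1+2\theta^2V-\theta^2|\zeta|^2)^{1/2}\big).
\]
Its limit $\mathcal H_0=|\zeta|^2/2-V$ has the rays $\ddot y=\nabla_yV$. The first term of \eqref{WKB} vanishes if $g$ is \emph{transported}, that is, if
\begin{equation}\label{transport}
g\cdot\big(c\,\partial_\tau S\,\det(\partial y/\partial y_0)\big)^{1/2}
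\end{equation}
is constant along the rays $y=y(\tau,y_0)$ of $\mathcal H_\theta$ belonging to $S$.

\begin{prop}\label{chain}
For each $\varepsilon>0$ there is $C_\varepsilon$ with the following property. For every large $M$ there exist $\lambda\geq M$ and a smooth function $c_M$ such that
\begin{itemize}
\item[(B1)] $c_M-1$ is supported in $\{|x'|<1/M,\ 0\leq x_n\leq1\}$;
\item[(B2)] $|c_M-1|\leq M^{-3}$ and $|\nabla^2c_M|\leq C_\varepsilon\log^2M$;
\item[(B3)] if $c=c_M$ on $\{|x'|<1/M\}\cup\{x_n<0\}$, then
\[
\n{W_\alpha(1)}_{p\to p}\gtrsim_{n,\alpha}\lambda^{n(1/p-1/2)-\alpha-\varepsilon}.
\]
\end{itemize}
\end{prop}

\begin{proof}
We choose a large integer $m$, then a small $\eta>0$, and then let $M\to\infty$, with
\[
\theta=M^{-N_1},\qquad\lambda=M^{dm+N_2}.
\]
Exponents denoted by $C_0$ depend only on $n$. We take $N_1$ large compared with them, and $N_2$ large compared with $N_1$; both depend only on $n$. Constants $C_m$ are independent of $\eta$ and $M$. Other implicit constants, and terms $o(1)$, may depend on $m$ and $\eta$.

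\emph{Step 1: the coefficient.} Let $\sigma$ be smooth and non-decreasing, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$. For $0\leq\tau\leq3$ set
\[
f(\tau)=M^{\sigma(\tau-1)},\qquad\gamma=\int_0^3f^{-2}\in[1,3],
\]
\[
h(\tau)=\begin{cases}1-\gamma^{-1}\tau\sigma(\tau/\eta^2)&(0\leq\tau\leq1),\\[2pt] \gamma^{-1}f(\tau)\int_\tau^3f^{-2}&(\eta^2\leq\tau\leq3).\end{cases}
\]
The two formulas agree on $[\eta^2,1]$. Let $k_1=h''/h$ on $[0,\eta^2]$ and $k_1=0$ elsewhere, and let $k=k_1+f''/f$. Then $h''=kh$ and $|k|\lesssim\log^2M$.

Put $I_j=[-\frac12+j\eta,\frac12-j\eta]^d$. Take smooth functions $\psi,\phi$ with values in $[0,1]$, such that $\psi$ is supported in $I_1$ and equals $1$ on $I_2$, while $\phi$ is supported in $I_5$ and equals $1$ on $I_6$. Let $\ell_{j,a}$, for $1\leq j\leq m$ and $a\in\Z^d$, be independent random variables, uniform in $[0,1]$.

\emph{Stage $j$} is the slab $3j\leq\tau\leq3j+3$. Outside the stages $1,\dots,m$ we set $V=0$. In stage $j\geq1$, with $\tau$ measured from $3j$, we set
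\[
V=\chi\Big(\frac y{M^2}\Big)\bigg[\frac k2|y|^2+\sum_{a\in\Z^d}\psi(y-ha)\Big(\ell_{j,a}\frac{\sigma'(\tau/\eta^2)}{\eta^2}-\frac{k_1}2|y-ha|^2\Big)\bigg],
\]
where $\chi\in C_c^\infty(|y|<2)$ equals $1$ on the unit ball. The terms of the sum vanish unless $\tau\leq\eta^2$, and then their supports are disjoint because $h\geq1-\eta^2$. We have $|\nabla_y^2V|\lesssim\log^2M$, and all derivatives of $V$ of order at most $6$ are $O(M^{C_0})$. Hence the function $c$ of \eqref{parax} satisfies $|c-1|\leq M^{-3}$ and $|\nabla_x^2c|\lesssim\log^2M$, and it equals $1$ for $|x'|\geq2\theta M^2$.

\emph{Step 2: the limiting rays.} Let a ray of $\mathcal H_0$ enter a stage at $y_0\in a+I_3$ with slope $\zeta_0$, where $|a|\leq C_mM$ and $|\zeta_0|\leq C_m$. As long as $z=y-ha$ lies in $I_2$, and also for $\tau\geq\eta^2$, it satisfies $\ddot z=(f''/f)z$. During $[0,\eta^2]$ it moves by at most $C_m\eta^2\leq\eta/2$. Thus
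\begin{equation}\label{ray}
y(\tau)=h(\tau)a+f(\tau)\Big(y_0-a+\zeta_0\int_0^\tau f^{-2}\Big),
\end{equation}
which stays in $|y|\leq C_mM$. The ray leaves the stage with position and slope
\begin{equation}\label{exit}
M(y_0-a+\gamma\zeta_0),\qquad M^{-1}(\zeta_0-a/\gamma).
\end{equation}

We define inductively a tree of words $w=(a_1,\dots,a_j)$, and for each an affine slope field $Z_w$ at the end of stage $j$. For the empty word, $Z_w(y)=y/3$, and the children are the $a$ with $|a|\leq4+\sqrt d$. If $w=(w^-,a)$, its \emph{model rays} are the rays \eqref{ray} with $\zeta_0=Z_{w^-}(y_0)$, and $Z_w$ is their slope field at the exit. By \eqref{exit}, $DZ_w=\rho_wI$ with $0\leq\rho_w\leq M^{-2}$. For the model rays, the map $y_0\mapsto y(\tau)$ is a homothety with ratio in $[f(\tau),2f(\tau)]$.

The children of $w$ are the $(w,a')$ for which the cell $a'+I_0$ is within distance $1$ of the model image of $a+I_5$ at the exit. For large $M$ these cells lie in the model image of $a+I_4$. By \eqref{exit}, the bounds $|a'|\leq C_mM$ and $|Z_w|\leq C_m$ on these cells persist through the $m$ stages. There are at most $C_mM^{d(j-1)}$ words of length $j\geq1$. We denote by $\Omega_w$ the union of the model rays from $a+I_4$. None of these objects is random.

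\emph{Step 3: phases and amplitudes.} For the empty word take $S_w=|x|$ and $g_w=\theta^{d/2}|x|^{-d/2}b(x/|x|)$. Here $b$ is a bump function adapted to the cap of radius $\theta$ about $e_n$, with $\n b_2=1$. For $w=(w^-,a)$ of length $j$, continue $S_{w^-}$ through stage $j$ along the exact rays issuing from $a+I_3$, and call the result $S_w$. Let $g_w$ be the transport of $\phi(y_0-a)g_{w^-}$ along these rays.

We check by induction that this is possible, and that on the cells of the children of $w$, at the end of stage $j$,
\begin{equation}\label{ind}
\n{\nabla_ys_w-Z_w}_{C^3}\leq\theta,\qquad\n{g_w}_{C^2}\lesssim M^{-dj/2}.
\end{equation}
This is clear for $j=0$. Near the rays of Step 2, $\mathcal H_0$ is a polynomial of degree two in $(y,\zeta)$. Its flow within one stage is therefore affine, and its linear parts and their inverses are $O(M^{C_0})$. Also $\mathcal H_\theta-\mathcal H_0=O(\theta^2M^{C_0})$ in $C^5$. Conjugating by the affine flow, we see that within one stage the two flows differ by $O(\theta^2M^{C_0})$ in $C^3$.

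By \eqref{ray} and \eqref{ind} for $w^-$, the exact map $y_0\mapsto y(\tau)$ differs from the model homothety by $O(\theta M)$ in $C^3$. So it is a diffeomorphism, and $S_w$ is smooth. Moreover $S_w$ is defined on $\Omega_w$, the support of $g_w$ lies in $\Omega_w$, and the cells of the children cover this support at the exit.

By \eqref{exit}, the exact exit slope $\zeta$ differs from the model one by $O(\theta/M)$ in $C^3$. Since $\rho_w\leq M^{-2}$, we get $\zeta-Z_w(y)=O(\theta/M)$ in $C^3$ as a function of $y_0$, hence also as a function of $y$. This proves the first bound in \eqref{ind} for large $M$. The second follows from \eqref{transport}, since the Jacobian at the exit is a constant in $[M^d,(2M)^d]$ times $1+O_{C^2}(\theta)$.

The same description shows that, throughout stage $j$ (and for $\tau\geq1/4$ if $j=0$),
\begin{equation}\label{bounds}
S_w=\tau+o(1),\quad\nabla_xS_w=e_n+o(1),\quad|\partial_{\tau,y}^\beta g_w|\lesssim M^{C_0-dj/2}\quad(|\beta|\leq2).
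\end{equation}
In the last third $\Sigma_j=\{3j+2\leq\tau\leq3j+3\}$ of the stage, where $V=0$, we also have
\begin{equation}\label{sup}
|g_w|\leq C_mM^{-dj/2}.
\end{equation}

\emph{Step 4: the pulses rarely overlap.} For $w$ of length $j$ put
\[
U_w=\lambda^{1/2}\theta^{-d/2}|g_wF'(\lambda(t-S_w))|\,1_{\Sigma_j}.
\]
In $\Sigma_j$ we can use the coordinates $(\tau,y_*)$, where $y_*$ is the exit position of the ray of $S_w$ through $(\tau,y)$. Then $dx\approx\theta^d\,d\tau\,dy_*$, and $\partial S_w/\partial\tau\geq1/2$ at fixed $y_*$. By \eqref{sup} and the count of words,
\begin{equation}\label{diag}
\sum_w\n{U_w}_2^2\leq C_m,\qquad\sum_w\n{(1-\phi_w)U_w}_2^2\leq C_m\eta,
\end{equation}
where $\phi_w=\sum_a\phi(y_*-a)$. The second bound holds because $\phi\neq1$ only on a fraction $O(\eta)$ of a cell.

Let $w\neq w'$ have length $j$, and choose $i$ with $a_i\neq a_i'$. Differentiating $|\nabla S|^2=1+2\theta^2V$ with respect to $\ell=\ell_{i,a_i}$ gives
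\[
\frac d{d\tau}\partial_\ell S=\frac{\theta^2\partial_\ell V}{\partial_\tau S}
\]
along rays. Followed backwards, a ray of $S_w$ crosses the initial layer of stage $i$ where $\psi(y-ha_i)=1$, while a ray of $S_{w'}$ crosses it where this function vanishes. Hence, on $\Omega_w\cap\Omega_{w'}\cap\Sigma_j$,
\[
\partial_\ell S_w\geq\theta^2/2,\qquad\partial_\ell S_{w'}=0.
\]
At fixed $x$, the integral of $|F'(\lambda(t-S_w))|$ in $\ell$ is thus $O((\lambda\theta^2)^{-1})$. Using \eqref{sup} and then integrating in $x$, we get $\mathbb E\int U_wU_{w'}\,dx\lesssim M^{d-dj}(\lambda\theta^2)^{-1}$. Therefore, uniformly in $t$,
\begin{equation}\label{cross}
\mathbb E\sum_{w\neq w'}\int U_wU_{w'}\,dx\lesssim\frac{M^{dm}}{\lambda\theta^2}=o(1).
\end{equation}

\emph{Step 5: the approximate solution.} For $w$ of length $j<m$ put
\[
\tilde g_w=\big(1-\sigma(\tau-3j-2)(1-\phi_w)\big)g_w,
\]
and put $\tilde g_w=g_w$ for $j=m$. In stage $j$ define
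\[
v=\lambda^{-1/2}\theta^{-d/2}\sum_{|w|=j}\tilde g_wF(\lambda(t-S_w)).
\]
Near the end of a stage each term equals the sum of those of its children, so $v$ is smooth across the stages. We consider $1\leq t\leq T:=3m+5/2$. We cut $v$ off near the origin as we did $v_b$, and also in $3m+11/4\leq\tau\leq3m+3$. By \eqref{bounds} and the rapid decay of $F$, these cutoffs cause negligible errors, and $\cE(v-v_b,1)=o(1)$.

By \eqref{bounds} and the triangle inequality, the last term of \eqref{WKB} contributes
\[
O(\lambda^{-1/2}\theta^{-2}M^{C_0+dm/2})=o(1)
\]
to $\n{\Box v}_2$. Since $\phi_w$ is constant along rays, the first term contributes only where $\sigma$ is differentiated, and it is at most $C\sum_w(1-\phi_w)U_w$. By \eqref{diag} and \eqref{cross},
\[
\mathbb E\int_1^T\n{\Box v}_2\,dt\leq C_m\eta^{1/2}+o(1).
\]
Take $\eta$ small. By Markov's inequality we can fix the $\ell_{j,a}$ so that this integral is at most $1/30$ and the sum in \eqref{cross} is $o(1)$ at $t=T$.

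\emph{Step 6: conclusion.} So far we have used only the values of $c$ on $\{|x'|<1/M\}$, which contains the support of $v$. Let now $c$ be any coefficient with these values which equals $1$ for $\tau<3$, and let $u$ be given by Lemma \ref{source}. Since $\n b_{C^N}\lesssim\theta^{-N-d/2}$, we have $\cE(u,T)=1+o(1)$ and $\cE(u-v,T)\leq1/20$.

At time $T$, the function $v$ is negligible outside $\Sigma_m$, and $\n{\sum U_w}_2\lesssim1$. By \eqref{bounds}, $c^{1/2}\nabla v=-e_n\partial_tv+o(1)$ in $L^2$. Hence
\[
\n{\partial_tv(T)}_2\geq\frac{19}{20\sqrt2}-o(1).
\]
Apply Lemma \ref{spread} to $\partial_tu(T)$ and the terms of $1_{\Sigma_m}\partial_tv(T)$. By \eqref{sup} we may take
\[
\mu=C_m\lambda^{1/2}\theta^{-d/2}M^{-dm/2}=C_mM^{(N_2+dN_1)/2}.
\]
With Lemma \ref{source} this gives
\[
\n{W_\alpha(T)}_{p\to p}\gtrsim M^{-C_1}\lambda^{n(1/p-1/2)-\alpha},
\]
where $C_1$ depends only on $n$. Choose $m>2C_1/\varepsilon$, so that $M^{C_1}\leq\lambda^{\varepsilon/2}$.

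Finally, let $c_M$ be the coefficient of Step 1 composed with $x\mapsto Tx+3e_n$. The dilation turns $W_\alpha(1)$ into $(1+T^2L)^{-\alpha/2}e^{-iT\sqrt L}$, whose norm is at least $C_\alpha^{-1}T^{-\alpha}\n{W_\alpha(T)}_{p\to p}$ by \eqref{binom}. For large $M$, the constants depending on $m$ and $\eta$ are absorbed by $\lambda^{\varepsilon/2}$. This proves (B1)--(B3).
\end{proof}

For the endpoint, one layer of lenses is enough, but it must act on almost all directions.

\begin{prop}\label{layer}
Let $K$ be unbounded. For each $M\geq1$ there is a smooth $c_M:\R^n\to[1/2,2]$, equal to $1$ for $|x|\geq1$ and satisfying \eqref{class} with $C=1$, with the following property. If $c=c_M$ on $|x|<2$ and $\alpha=d(1/p-1/2)$, then $\n{W_\alpha(1)}_{p\to p}\gtrsim_{n,p}M^\alpha$.
\end{prop}

\begin{proof}
We work at time $5$ and dilate at the end. We choose $\eta=\eta(n)$ small, then $\theta=\theta(n,M,K)$ small, and then let $\lambda\to\infty$.

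By Vitali's theorem, finitely many disjoint caps of radii $\arctan\theta_i$, with $\theta_i\leq\theta$, cover the sphere except for a set of measure $\eta$. In the cone over the $i$th cap use \eqref{parax}, with parameter $\theta_i$ and the $\tau$-axis through the centre of the cap. The cone is then $|y|<\tau$. Define $c$ there by
\[
V=\tfrac12k(\tau)\psi(y/\tau)|y|^2.
\]
Here $\psi\in C_c^\infty(|y|<1)$ equals $1$ for $|y|\leq1-\eta$, and $k\geq0$ is smooth, supported in $[3,3+\eta/M]$, with $\int k=M$. Put $c=1$ outside the cones. The second differences of $c$ are at most $C_M\min(|h|^2,\theta^2)$. Since $K(\delta)\to\infty$, this gives \eqref{class} with $C=1$ for small $\theta$, also after the dilation.

Let $f''=kf$, with $f(\tau)=\tau$ for $\tau\leq3$. Then $f\leq\tau/(1-\eta)$ on $\supp k$, and $f\approx M$ on $[4,6]$. For $|y_0|\leq1-3\eta$, the limiting rays from the origin are therefore $y=f(\tau)y_0$, and they cross the lens where $\psi=1$. For small $\theta$ the exact rays are $C^1$-close to these and meet no other lens. So $|x|$ continues along them to a smooth phase $S_i$ for $\tau\leq6$.

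Let $b$ be the positive constant with $\n b_2=1$. Let $0\leq b_i\leq b$ be a smooth function of the direction, equal to $b$ for $|y_0|\leq1-5\eta$ and to $0$ for $|y_0|\geq1-4\eta$. Transport $|x|^{-d/2}b_i$ to an amplitude $g_i$. By \eqref{transport}, $|g_i|\lesssim M^{-d/2}$ for $4\leq\tau\leq6$, with a constant depending only on $n$. Put
\[
v=\lambda^{-1/2}\sum_ig_iF(\lambda(t-S_i)),
\]
cut off near the origin and near $|x|=6$. By \eqref{WKB}, $\n{\Box v}_2=o(1)$ for $1\leq t\leq5$. The solution $u$ of Lemma \ref{source} thus satisfies
\[
\cE(u-v,5)\leq\Big\|b-\sum b_i\Big\|_2+o(1)\leq\frac1{20}.
\]

At a common point of $\{S_i=5\}$ and $\{S_j=5\}$, $i\neq j$, the two gradients are unit vectors close to $x/|x|$. They are distinct, since they belong to different rays. So these hypersurfaces are transversal, and all cross terms are $o(1)$. In particular $2\n{\partial_tv(5)}_2^2=\cE(v,5)^2+o(1)$. Lemma \ref{spread}, with $\mu\approx\lambda^{1/2}M^{-d/2}$, gives
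\[
\n{\partial_tu(5)}_p\gtrsim(M^d/\lambda)^{1/p-1/2}.
\]
On comparing with Lemma \ref{source}, the powers of $\lambda$ cancel and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{single}]
Only the counterexamples remain. A second difference of a sum of functions with disjoint supports involves at most three of them. So if the summands satisfy \eqref{class} with a common constant, their sum satisfies \eqref{class} too.

For Theorem \ref{main} (i), take the functions of Proposition \ref{layer} and put
\[
c=1+\sum_{M=1}^\infty\big(c_M(\cdot-10Me_1)-1\big).
\]
Then $cI\in\cZ_K$, and $W_\alpha(1)$ is unbounded for $\alpha=d(1/p-1/2)$. It is then unbounded for smaller $\alpha$, since negative powers of $1+L$ are bounded.

For the functions of Proposition \ref{chain}, consider $|h|\leq1/M$ and $|h|>1/M$ separately. By (B2), $c_M$ satisfies \eqref{class} with constant
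\begin{equation}\label{const}
\frac{C_\varepsilon\log^2M}{K(1/M)}+\frac4M.
\end{equation}
If \eqref{small} fails, fix $\varepsilon$ and choose large $M_j\geq2^{j+3}$ along which \eqref{const} is bounded. The tubes $|x'-2^{-j}e_1|<1/M_j$ are disjoint, so
\[
c=1+\sum_{j\geq1}\big(c_{M_j}(\cdot-2^{-j}e_1)-1\big)
\]
is continuous and $cI\in\cZ_K$. By (B3), $W_\alpha(1)$ is unbounded whenever $\alpha<n(1/p-1/2)-\varepsilon$. As $\varepsilon$ is arbitrary, this proves Theorem \ref{main} (ii).

Finally let $K(\delta)=\log^3(e/\delta)$. In the $j$th tube we can now use $\varepsilon=1/j$, with $M_j$ so large that \eqref{const} is at most $1$. The resulting $c$ equals $1$ outside a compact set, and $W_\alpha(1)$ is unbounded for every $\alpha<n(1/p-1/2)$. The second differences of $c$ are $O(|h|^s)$ for every $s<2$, so $c\in C^{1,\beta}$ for every $\beta<1$. This proves Theorem \ref{single}.
\end{proof}

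\end{document}
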